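# A Locally Compact Quantum Group Analogue of $SU(2,1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quantum analogue of $SU(2,1)$ in the von Neumann algebraic setting of Kustermans and Vaes. For $|q|=1$, $q\neq\pm1$, we prove that the Hopf $\ast$-algebra $U_q(\mathfrak{su}(2,1))$ integrates to a locally compact quantum group if and only if $q=e^{\pm i\pi/k}$ for an integer $k\geq2$. For these values, the comultiplication of each generator is the closure of its Drinfeld–Jimbo comultiplication, and there is a unitary universal $R$-matrix. The construction rests on a matrix valued quantum dilogarithm.

## 1 Introduction

Harmonic analysis on a semisimple Lie group starts from the Haar measure and the regular representation. For a $q$-deformation these become available once it is realised as a locally compact quantum group in the sense of Kustermans and Vaes [12, 13]. This is well understood for compact and complex groups, see [18]. For other real forms the generators are unbounded, and the sums that define the comultiplication need not have suitable closed extensions.

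The difficulty already appears for $SU(1,1)$ with real $q$, where Woronowicz [20] proved a no-go theorem. Following Korogodsky [11], Koelink and Kustermans [10] overcame it by passing to the normaliser of $SU(1,1)$ in $SL(2,\mathbb C)$. De Commer [3] gave a second construction. Caspers [2] developed a spherical Fourier transform for locally compact quantum groups and applied it to this example. He pointed out that no von Neumann algebraic $q$-deformation of $SU(n,1)$ was available for $n\geq2$.

For $|q|=1$ the first examples were the quantum $ax+b$ and $az+b$ groups [23, 21], with Haar weights obtained in [17, 22]. Recently De Commer, Schrader, Shapiro and Voigt [5] quantised the semigroup of totally positive matrices in $SL(N,\mathbb R)$. De Commer, Janssens and Malfait [4] treated the Borel parts of the other split classical groups. These two papers use form sums of positive operators, and positivity of the generators is essential there.

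In this paper we construct $SU_q(2,1)$. Here the involution exchanges the two simple root vectors, so they are not even normal. Our main result, Theorem 8.2, settles the existence problem on the unit circle:

> *Let $|q|=1$, $q\neq\pm1$. Then $U_q(\mathfrak{su}(2,1))$ integrates to a locally compact quantum group if and only if $q=e^{\pm i\pi/k}$ for some integer $k\geq2$.*

No self-adjoint extensions have to be chosen, no extra components are added, and no positivity condition is imposed on the root vectors. The quantum group has a unitary universal $R$-matrix. To our knowledge it is the first locally compact quantum group of Drinfeld–Jimbo type for a real simple Lie algebra that is neither compact, complex nor split.

The root vectors act through the finite $q$-oscillator, for which see [14]. We start from the product formula for the $R$-matrix of $\mathfrak{sl}_3$ [9], truncate its two outer factors, and replace the middle one by Faddeev's quantum dilogarithm at a non-real argument. All three factors are then unbounded, but their product is unitary. Three further ideas are borrowed. Obtaining a Haar weight as a twisted trace goes back to [17, 22]. Passing from a Borel subgroup to the whole group by the double of Baaj and Vaes [1] is also the route of [5]. Our model for the double is a variant of Kashaev's embedding into two Heisenberg doubles [8], see also [15].

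We make no claim for real $q$, which is the setting of [2]. For $|q|=1$ only quasi-split forms occur in the list of real forms [16], so $SU(2,1)$ is the only group $SU(n,1)$ with $n\geq2$ to consider. We use the word deformation in the sense of Definition 2.2. The analytic limit $k\to\infty$ and the Plancherel decomposition are not studied here.

### Structure of the paper

Section 2 fixes notation. In Section 3 we show that the restriction on $q$ is necessary. In Section 4 we introduce the matrix valued quantum dilogarithm. We use it in Sections 5 and 6 to construct the comultiplication and the Haar weights of the quantum Borel group. Section 7 gives an explicit model for the regular corepresentation of the double. In Section 8 we divide out a central subgroup and prove the main theorem.

## 2 Preliminaries and notation

We write $q=e^{i\hbar}$ with $0<\hbar<\pi$, and put $q^\lambda=e^{i\hbar\lambda}$ and $[n]=\sin(n\hbar)/\sin\hbar$. Hilbert spaces are separable and non-zero. We use leg numbering, $\iota$ is the identity map, and $\odot$ is the algebraic tensor product. Normal $\ast$-homomorphisms are also applied to affiliated operators. We write $f\asymp g$ if each side is bounded by a constant multiple of the other.

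### Quantum groups

A locally compact quantum group $(M,\Delta)$ is a von Neumann algebra with a coassociative, normal, unital $\ast$-homomorphism $\Delta:M\to M\otimes M$ that admits left and right invariant normal, semi-finite, faithful weights [13]. Right invariance of $\psi$ means that $\psi((\iota\otimes\omega)\Delta(f))=\psi(f)\omega(1)$ for all $\omega\in M_\ast^+$ and all $f\geq0$ with $\psi(f)<\infty$.

A corepresentation is a unitary $X\in M\otimes B(\mathcal K)$ with $(\Delta\otimes\iota)X=X_{13}X_{23}$. We put $X\top Y=X_{12}Y_{13}$, and write $X\sim Y$ if infinite multiples of $X$ and $Y$ are equivalent. We call $X$ *regular* if $X\sim\mathbb W$, where $\mathbb W$ is the multiplicative unitary.

Let $X$ be regular. Fell's absorption principle gives $X\top Y\sim X\sim Y\top X$ for every $Y$. The first leg of $X$ generates $M$, and the second leg generates a copy of the dual $\hat M$. On this copy, $(\iota\otimes\delta)X=X\top X$ defines the opposite $\delta$ of the dual comultiplication. Moreover, $X^\ast$ is regular for $(M,\Delta^{\rm op})$.

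**Theorem 2.1** (Baaj–Vaes). *Let $(M,\Delta)$ be a locally compact quantum group.*

1. *Let $R\in M\otimes M$ be a unitary with $R_{21}=R$ and $(\iota\otimes\Delta)R=R_{12}R_{13}$. Then $M\otimes M$ is a locally compact quantum group for*
$$\Delta_R(f\otimes g)=R_{23}^\ast\,\Delta^{\rm op}(f)_{13}\Delta(g)_{24}\,R_{23}.$$
*Its multiplicative unitary has the form $U_{13}^\ast V_{23}$, where $U,V$ are corepresentations of $(M,\Delta)$.*
2. *A von Neumann subalgebra $M_0\subseteq M$ with $\Delta(M_0)\subseteq M_0\otimes M_0$ that is preserved by the scaling group and the unitary antipode is a locally compact quantum group.*

Part (1) is [1, Theorem 5.3 and Section 8] for the bicharacter $R^\ast$. Part (2) is [1, Proposition A.5].

### The Hopf $\ast$-algebra

Let $a_{11}=a_{22}=2$ and $a_{12}=a_{21}=-1$. The algebra $U_q(\mathfrak{su}(2,1))$ is generated by $E_j$, $F_j$ and commuting invertible elements $K_j$, $j=1,2$, with
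$$K_jE_l=q^{a_{jl}}E_lK_j,\qquad K_jF_l=q^{-a_{jl}}F_lK_j,\qquad [E_j,F_l]=\delta_{jl}\frac{K_j-K_j^{-1}}{q-q^{-1}}.$$
For $j\neq l$ we impose the Serre relations $E_j^2E_l-[2]E_jE_lE_j+E_lE_j^2=0$, and likewise for the $F_j$. The involution and comultiplication are
$$E_1^\ast=E_2,\qquad F_1^\ast=F_2,\qquad K_1^\ast=K_2,$$
$$\Delta_0K_j=K_j\otimes K_j,\qquad\Delta_0E_j=E_j\otimes1+K_j\otimes E_j,\qquad\Delta_0F_j=F_j\otimes K_j^{-1}+1\otimes F_j .$$
At $q=1$ this gives the quasi-split, non-split real form of $\mathfrak{sl}_3$, which is $\mathfrak{su}(2,1)$.

**Definition 2.2.** A locally compact quantum group $(\mathcal M,\delta)$, with $\mathcal M\subseteq B(\mathcal K)$, *integrates* $U_q(\mathfrak{su}(2,1))$ if there is a $\ast$-representation $\rho$ on a dense subspace $\mathcal D\subseteq\mathcal K$ such that $\rho(E_1)\neq0$ and, with $g$ running through the generators,

1. the closures $\overline{\rho(g)}$ are affiliated with $\mathcal M$ and generate it, and $\overline{\rho(g^\ast)}=\rho(g)^\ast$;
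2. $\delta(\overline{\rho(g)})$ is the closure of the operator $(\rho\otimes\rho)\Delta_0(g)$ on $\mathcal D\odot\mathcal D$.

### Weyl operators

On $\mathcal K=L^2(\mathbb R^d)\otimes\mathbb C^n$, let $s_j$ be the coordinates and $p_j=\frac{i\hbar}2\partial_j$, so that $[p_j,s_j]=i\hbar/2$. A *linear form* is a real linear combination of these, viewed as a self-adjoint operator. A *matrix* is an operator acting on $\mathbb C^n$ only. We put
$$\mathcal E=\mathcal E(\mathcal K)=\bigcap_\ell{\rm Dom}(e^\ell),$$
where $\ell$ runs through the linear forms. This space consists of the entire functions that decay faster than every exponential on each horizontal tube. It is preserved by exponentials of complex linear forms, which multiply by the Weyl relations, and by unitaries that permute the linear forms.

**Lemma 2.3.** *For linear forms $\ell_1,\dots,\ell_r$, the space $\mathcal E$ is dense in $\bigcap_j{\rm Dom}(e^{\ell_j})$ for the joint graph norm. On a tensor product of two such spaces, the same holds for $\mathcal E\odot\mathcal E$.*

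*Proof.* Put $I_\varepsilon=e^{-\varepsilon|s|^2}e^{-\varepsilon|p|^2}$. Each $e^\ell I_\varepsilon$ is bounded. On ${\rm Dom}(e^\ell)$ it equals $I_\varepsilon^\ell e^\ell$, where $I^\ell_\varepsilon$ arises from $I_\varepsilon$ by an imaginary translation of $s$ and $p$. Since $I^\ell_\varepsilon\to1$ strongly as $\varepsilon\to0$, the first claim follows. For the second, note that $I_\varepsilon$ maps algebraic tensors into $\mathcal E\odot\mathcal E$. ∎

### The quantum dilogarithm

For $|{\rm Im}\,v|<(\pi+\hbar)/2$ put
$$\Phi(v)=\exp\Big(-\int_{\mathbb R+i0}\frac{e^{-2ivt}}{4\sinh(\pi t)\sinh(\hbar t)}\frac{dt}t\Big).$$
This is the reciprocal of Faddeev's function in a rescaled variable, see [7, Appendix]. It extends meromorphically to $\mathbb C$ and satisfies
$$\Phi(v+\tfrac{i\hbar}2)=(1+e^{2v})\Phi(v-\tfrac{i\hbar}2),\qquad\overline{\Phi(\bar v)}=\Phi(v)^{-1}.\tag{2.1}$$
Uniformly on closed substrips, $\Phi(v)\to1$ as ${\rm Re}\,v\to-\infty$, and
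$$|\Phi(v)|\asymp(1+e^{2{\rm Re}\,v})^{{\rm Im}\,v/\hbar}.\tag{2.2}$$

On $\mathcal E(L^2(\mathbb R))$ consider multiplication by $w=e^v$ and the operators
$$(S^\lambda f)(v)=f(v+i\hbar\lambda/2),\qquad T=e^{i\hbar\partial^2/4},\qquad L=TS^{-2}.$$
They satisfy
$$Sw=q^{1/2}wS,\qquad Tw=q^{1/4}wST,\qquad Lw=q^{-3/4}wSL.\tag{2.3}$$
They extend to bijections of the linear dual $\mathcal E^\ast$, which contains the functions of at most exponential growth. If such a function is holomorphic and of exponential growth on a strip, Cauchy's theorem shows that $S^\lambda$ acts by analytic continuation within that strip.

The next lemma is a form of the Fourier transformation formula in [7]. We include a proof in our normalisation.

**Lemma 2.4.** *For $0<\hbar\leq\pi/2$ we have $T\Phi=\gamma\,S^{1+\pi/\hbar}(1/\Phi)$ in $\mathcal E^\ast$, with $|\gamma|=1$.*

*Proof.* First let $\hbar<\pi/2$. Put $h=w\Phi$ and $g(v)=e^v/\Phi(v+i\pi/2+i\hbar)$. By (2.2), both decay exponentially at both ends of the strip $-(\pi+\hbar)/2<{\rm Im}\,v<-\hbar/2$. Applying the unitary $T$ to $h$ on each horizontal line gives a holomorphic function $f$ on this strip, bounded on closed substrips.

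By (2.1) we have $Sh=q(1+w^2)S^{-1}h$. Hence $qS^{-1}f=(1-q^2w^2)Sf$ by (2.3), and $g$ satisfies the same equation. The strip is wider than $\hbar$, so $f/g$ extends to an entire function of period $i\hbar$. It is therefore a Laurent series in $e^{2\pi v/\hbar}$. By (2.2) it is $O(e^{\pi|{\rm Re}\,v|/\hbar})$, so it is constant. On the middle line of the strip $|g|=|h|$, so the constant has modulus one. Now use $Th=q^{1/4}wST\Phi$ and cancel $wS$.

The case $\hbar=\pi/2$ follows by pairing with a test function and using dominated convergence in $\hbar$. ∎

## 3 The admissible values of $q$

The restriction on $q$ comes from the Serre relations alone. No regularity of the representation is needed.

**Proposition 3.1.** *Suppose that $U_q(\mathfrak{su}(2,1))$ has a $\ast$-representation on a pre-Hilbert space $\mathcal D$ in which $E_1\neq0$. Then $\pi/\hbar$ is an integer.*

*Proof.* Let $x,y$ represent $E_1,E_2$, and put $P_j=[j]xy-[j-1]yx$ for $j\in\mathbb Z$. The relation $xP_j=P_{j+1}x$ is trivial for $j=0$ and is a Serre relation for $j=1$. It holds for all $j$, since $P_{j+1}=[2]P_j-P_{j-1}$. Taking adjoints gives $P_jy=yP_{j+1}$. Hence $P_0P_1=yP_2x=P_1P_0$, and
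$$x^ny^n=P_1\cdots P_n,\qquad y^nx^n=P_0P_{-1}\cdots P_{1-n}.\tag{3.1}$$
These operators are positive. We also regard the $P_j$ as linear functions of two real variables $P_0,P_1$. In suitable polar coordinates, $P_j=r\sin(\theta+j\hbar)$.

Assume that $\pi/\hbar\notin\mathbb Z$. Then $2\hbar\mathbb Z+\pi\mathbb Z$ is either dense or has a generator in $(0,\hbar]$. So there is a $J\geq2$ such that, for every $\theta$, some $\theta+2j\hbar$ with $1\leq j\leq J$ lies in $[-\hbar,0]+\pi\mathbb Z$. For that $j$ we have $P_{2j}P_{2j+1}\leq0$. Thus, off finitely many lines, both signs occur among the polynomials $g_j=P_1\cdots P_{2j+1}$, $0\leq j\leq J$.

By a theorem of Witt [19], a quadratic form in at least three variables over $\mathbb R(t)$ is isotropic if it is indefinite at all but finitely many real $t$. After homogenising, we obtain real homogeneous polynomials $f_j$, not all zero, with $\sum_jg_jf_j^2=0$. Each summand is a positive operator by (3.1), so each vanishes on $\mathcal D$. Hence a non-zero homogeneous polynomial in $P_0,P_1$ annihilates $\mathcal D$.

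The operator $\Sigma=P_0+P_1$ is positive and non-zero, so it is injective on $\Sigma\mathcal D\neq0$. Factoring our polynomial over $\mathbb C$ gives a non-zero $\eta\in\Sigma\mathcal D$ that is killed by a linear factor. This factor is not a multiple of $\Sigma$, so $P_j\eta=c_j\Sigma\eta$ for scalars $c_j$. Since $\langle\Sigma^n\eta,\eta\rangle>0$, equation (3.1) gives
$$c_1\cdots c_n\geq0,\qquad c_0c_{-1}\cdots c_{1-n}\geq0,\qquad n\geq1.$$
In particular $c_j=c\sin(\theta+j\hbar)$ with $c>0$ and $0\leq\theta\leq\pi-\hbar$. The least $j\geq1$ with $\theta+j\hbar\geq\pi$ must then satisfy $\theta+j\hbar=\pi$. Likewise $\theta=l\hbar$ for some integer $l\geq0$. So $\pi=(j+l)\hbar$, a contradiction. ∎

## 4 A matrix valued quantum dilogarithm

We introduce the von Neumann algebra of the quantum Borel group and the unitary on which the construction depends.

**Notation 4.1.** From now on $\hbar=\pi/k$ with an integer $k\geq2$. Put $\zeta=q^{3/2}$ and let $m>k$ be its order. On $\mathbb C^k$, with basis $e_0,\dots,e_{k-1}$, put $Ne_n=ne_n$ and $ae_n=[n]^{1/2}e_{n-1}$. On $\mathbb C^m$, let $z={\rm diag}(1,\zeta,\dots,\zeta^{m-1})$ and let $\hat u$ be the cyclic shift with $\hat uz=\zeta z\hat u$. On $H=L^2(\mathbb R)\otimes\mathbb C^k\otimes\mathbb C^m$ define
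$$u=\zeta^{-N}z,\qquad x=e^sa,\qquad y=x^\ast,\qquad K=e^pu,\qquad M=\{z\}'.$$

Since $[k]=0$, we have $a^\ast a=[N]$ and $aa^\ast=[N+1]$. Also $ua=\zeta au$. Consequently, on $\mathcal E$,
$$Kx=q^2xK,\qquad Ky=q^{-1}yK,\qquad x^2y-[2]xyx+yx^2=0.\tag{4.1}$$
The algebra $M$ is a sum of $m$ type I factors, and it is generated by $x$ and $K$. By the Stone–von Neumann theorem, a normal representation of $M$ is given by a Weyl pair $(s,p)$ together with operators $a,u$ commuting with it. Here $a$ is a multiple of the above oscillator, and $u$ is a unitary with $u^m=1$ and $ua=\zeta au$.

The symmetry $[n]=[k-n]$ has the following consequence.

> (O) If $d$ is a unitary matrix commuting with $N$, then some unitary matrix conjugates $(a,N)$ into $(a^\ast d,\,k-1-N)$.

Hence $M$ has a second normal representation $\hat\pi$ on $H$, given by
$$\hat\pi(s)=p-s,\qquad\hat\pi(p)=-s,\qquad\hat\pi(a)=iq^{1/4}a^\ast q^Nu,\qquad\hat\pi(u)=\hat u .$$
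We have $\hat\pi(z)=\zeta^{k-1-N}\hat u$. Therefore $\hat\pi$ is faithful. Since $M'$ consists of the functions of $z$, it also follows that
$$\hat\pi(M)\cap M'=\mathbb C.\tag{4.2}$$

Put $\mathrm e(t)=\sum_{j=0}^{k-1}q^{-j(j-1)/2}t^j/[j]!$, and let $P_j$ now denote the spectral projection of $u$ for $\zeta^j$. Define
$$\Theta=\mathrm e(ix\otimes x)\;\Phi\big(s_1+s_2+\tfrac{i\hbar}2(k-1-N_1-N_2)\big)\;\mathrm e(iy\otimes y),$$
$$\chi=e^{-\frac{2i}\hbar p\otimes p}\sum_{j,l\in\mathbb Z/m}\zeta^{jl}P_j\otimes P_l,\qquad R=\Theta\chi .$$
We read $\Theta$ as a matrix valued function of $s_1+s_2$. Both $\Theta$ and $\chi$ are invariant under the flip.

Put $v=p_1-s_1+s_2$, $w=e^v$ and $b=u\otimes a$. Then $(\hat\pi\otimes\iota)\Theta=G(v)$, where $G=\mathrm e(A)\,\Psi\,\mathrm e(B)$ and
$$A=-q^{1/4}w\,a_1^\ast q^{N_1}b,\qquad\Psi=\Phi\big(v+\tfrac{i\hbar}2(N_1-N_2)\big),\qquad B=q^{-1/4}w\,b^\ast q^{-N_1}a_1.$$
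The matrices $A$ and $B$ are nilpotent, and $|N_1-N_2|\leq k-1$. So $G$ and $G^{-1}$ are holomorphic for $|{\rm Im}\,v|<\hbar$, with at most exponential growth on closed substrips. Moreover, $G(v)\to1$ as $v\to-\infty$.

For any matrix $b$ commuting with $N_1$, consider the system
$$\Xi a_1=(a_1+q^{-1/4}wb)\,S^{-1}\Xi,\qquad\Xi a_1^\ast=(a_1^\ast+q^{-1/4}wb^\ast)\,S^{-1}\Xi.\tag{4.3}$$
The unknown $\Xi$ is a matrix whose entries are meromorphic functions or elements of $\mathcal E^\ast$. Let $\Pi_j$ be the projection onto $\ker(N_1-j)$.

**Lemma 4.2.** *A solution $\Xi$ of (4.3) is determined by $\Pi_0\Xi\Pi_0$.*

*Proof.* The first equation gives $(a_1+q^{-1/4}wb)S^{-1}\Xi\,\Pi_0=0$. This expresses $\Pi_{j+1}\Xi\Pi_0$ in terms of $\Pi_j\Xi\Pi_0$. The second equation expresses $\Xi\Pi_{j+1}$ in terms of $\Xi\Pi_j$. ∎

**Proposition 4.3.** *The function $G$ solves (4.3) with $b=u\otimes a$, and $G(v)$ is unitary for real $v$. In particular, $R$ is a unitary in $M\otimes M$.*

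*Proof.* Adjoin to the meromorphic matrix valued functions a symbol $\alpha$ with $\alpha f=(S^{-1}f)\alpha$. This gives a $\ast$-algebra, with $\alpha^\ast=\alpha$ and $f^\ast(v)=f(\bar v)^\ast$, in which $B=-A^\ast$. Put
$$X=a_1\alpha,\qquad X'=q^{-1/4}wb\,\alpha,\qquad Y=X^\ast,\qquad Y'=X'^\ast,\qquad C=a_1^\ast q^{N_1-N_2}w^2\alpha.$$
From $ba_1=\zeta a_1b$, $ba_1^\ast=\zeta^{-1}a_1^\ast b$ and $[n+1]-q[n]=q^{-n}$ we get
$$[A,X]=X',\qquad AX'=q^2X'A,\qquad X'A^{k-1}=0,\qquad[A,Y]=0,\tag{4.4}$$
$$[A,Y']=-C,\qquad CA=q^2AC,\qquad A^{k-1}C=0.$$
It follows that $[A^j,X]=q^{j-1}[j]X'A^{j-1}$ and $[A^j,Y+Y']=-q^{j-1}[j]A^{j-1}C$. Therefore
$$\mathrm e(A)X=(X+X')\mathrm e(A),\qquad\mathrm e(A)(Y+Y'+C)=(Y+Y')\mathrm e(A).$$
In the same way, the adjoints of (4.4) give
$$\mathrm e(B)X=X\mathrm e(B),\qquad\mathrm e(B)Y=(Y+Y')\mathrm e(B).$$
Finally, $\Psi$ commutes with $X$ and $Y'$, and (2.1) gives $\Psi Y=(Y+C)\Psi$. Combining these relations, we find $GX=(X+X')G$ and $GY=(Y+Y')G$. This is (4.3).

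Taking adjoints shows that $G^\ast G$ commutes with $X$ and $Y$, so it solves (4.3) with $b=0$. By Lemma 4.2 it suffices to prove $\Pi_0G^\ast G\Pi_0=\Pi_0$. We have $G\Pi_0=\mathrm e(A)\Phi(v-i\hbar N_2/2)\Pi_0$. On the subspace $N_2=n$, the corner of $G^\ast G$ is therefore the scalar
$$\frac{\Phi(v-i\hbar n/2)}{\Phi(v+i\hbar n/2)}\sum_{j=0}^n\frac{[n]!}{[j]!\,[n-j]!}w^{2j}.$$
By the $q$-binomial theorem the sum equals $\prod_{j=0}^{n-1}(1+q^{n-1-2j}w^2)$. By (2.1) the scalar is $1$. ∎

## 5 The comultiplication of the quantum Borel group

We show that $R$ implements the expected comultiplication, and we determine its domain exactly. Coassociativity follows from this description.

Put $W=(\hat\pi\otimes\iota)R=G(v)\chi_f\chi_c$, where
$$\chi_c=e^{\frac{2i}\hbar s\otimes p},\qquad\chi_f=\sum_j\hat\pi(P_j)\otimes u^j.$$
Define $\Delta(f)=W(f\otimes1)W^\ast$ for $f\in M$. Conjugation by $\chi_f\chi_c$ fixes $s_1$ and $a_1$, and sends $p_1$ to $p_1+p_2$ and $u_1$ to $u_1u_2$. The unitary $G=G(v)$ lies in $M\otimes M$ and commutes with $p_1+p_2$ and $u_1u_2$. So $\Delta$ maps into $M\otimes M$, and
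$$\Delta(p)=p_1+p_2,\qquad\Delta(u)=u\otimes u,\qquad\Delta(e^s)=Ge^{s_1}G^\ast,\qquad\Delta(x)=G(x\otimes1)G^\ast.$$

**Proposition 5.1.** *Put $\alpha=e^s\otimes1$ and $\beta=e^p\otimes e^s$. Then ${\rm Dom}(\Delta(e^s))={\rm Dom}(\alpha)\cap{\rm Dom}(\beta)$. On this domain $\|\Delta(e^s)\xi\|^2\asymp\|\alpha\xi\|^2+\|\beta\xi\|^2$, and*
$$\Delta(x)=x\otimes1+K\otimes x,\qquad\Delta(y)=y\otimes1+K^\ast\otimes y.$$

*Proof.* Put $G_-=S^{-1}G$. We first show that, uniformly in $v\in\mathbb R$ and in the finite dimensional vector $\eta$,
$$(1+e^v)\|G_-(v)\eta\|\asymp\|\eta\|.\tag{5.1}$$
Write $\eta'=G_-(v)\eta$ and $\lambda=q^{-1/4}e^v$. Proposition 4.3 gives
$$\|a_1\eta\|^2+\|a_1^\ast\eta\|^2=\|(a_1+\lambda b)\eta'\|^2+\|(a_1^\ast+\lambda b^\ast)\eta'\|^2.$$
The matrices $a^\ast a+aa^\ast$ and $b^\ast b+bb^\ast$ are invertible, so (5.1) holds for large $|v|$. On compact sets it holds because $G_-$ is continuous and invertible.

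Since $[v,s_1]=i\hbar/2$, we may write $H\otimes H=L^2(\mathbb R,dv)\otimes\mathcal L$ in such a way that $\alpha=S^{-1}$ and $\beta=q^{-1/4}w\alpha$ on $\mathcal D_0=\mathcal E\odot\mathcal L$. As in Lemma 2.3, $\mathcal D_0$ is a core for $\alpha$ and for $\beta$, and it is dense in ${\rm Dom}(\alpha)\cap{\rm Dom}(\beta)$ for the joint graph norm.

For $\xi\in\mathcal D_0$, a contour shift shows that $G\xi$ lies in both domains, with
$$\alpha G\xi=G_-\alpha\xi,\qquad\beta G\xi=q^{-1/4}wG_-\alpha\xi.$$
By (5.1), $\|\alpha G\xi\|^2+\|\beta G\xi\|^2\asymp\|\alpha\xi\|^2$. By (4.3),
$$Ga_1\alpha\xi=(a_1\alpha+b\beta)G\xi,\qquad Ga_1^\ast\alpha\xi=(a_1^\ast\alpha+b^\ast\beta)G\xi.$$
These statements extend to ${\rm Dom}(\alpha)$. In particular, $G\,{\rm Dom}(\alpha)$ is closed in ${\rm Dom}(\alpha)\cap{\rm Dom}(\beta)$ for the joint graph norm. It contains $\mathcal D_0$, since the same contour shift applies to $G^{-1}$. So it is the whole intersection. ∎

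**Definition 5.2.** A normal representation $\sigma$ of $M$ on $L^2(\mathbb R^d)\otimes\mathbb C^n$ is *tame* if:

1. $\sigma(p)$ is a linear form and $\sigma(u)$ is a matrix;
2. there are finitely many linear forms $\ell_j$ with ${\rm Dom}(\sigma(e^s))=\bigcap_j{\rm Dom}(e^{\ell_j})$ and $\|\sigma(e^s)\xi\|^2\asymp\sum_j\|e^{\ell_j}\xi\|^2$;
3. on $\mathcal E$, the operator $\sigma(x)$ is a finite sum of matrices times exponentials of linear forms.

The representations $\iota$ and $\hat\pi$ are tame. For tame $\sigma$, the space $\mathcal E$ is an invariant core for $\sigma(x)$ and $\sigma(y)$ by Lemma 2.3. The relations (4.1) hold on it. For the Serre relation one sees this by cutting down with spectral projections of $\sigma(s)$. For operators $X$ as in (3), a relation $[\ell,X]=cX$ is equivalent to $e^{\lambda\ell}Xe^{-\lambda\ell}=e^{\lambda c}X$ for all $\lambda\in\mathbb C$.

**Lemma 5.3.** *Let $\sigma$ and $\sigma'$ be tame.*

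1. *If a linear form $t$ commutes with $\sigma(M)$, then adding $t$ to $\sigma(s)$ or to $\sigma(p)$ gives a tame representation.*
2. *The representation $(\sigma\otimes\sigma')\Delta$ is tame, and $\mathcal E\odot\mathcal E$ is a core for the images of $x$, $y$ and $K$.*

*Proof.* (1) Only condition (2) for $\sigma(s)+t$ needs proof. The unitary $e^{i\tau t}$ preserves $\|\sigma(e^s)\xi\|$ and multiplies $\|e^{\ell_j}\xi\|$ by $e^{c_j\tau}$ for some real $c_j$. Hence all $c_j$ vanish, so $t$ commutes with each $\ell_j$. Apply condition (2) to $e^t1_{[-n,n]}(t)\xi$ and let $n\to\infty$. This gives condition (2) with the forms $\ell_j+t$.

(2) Proposition 5.1 remains true in every normal representation of $M\otimes M$. Apply it in $\sigma\otimes\sigma'$, and use part (1) for $1\otimes\sigma'$ and $t=\sigma(p)\otimes1$. The last claim follows from Lemma 2.3. ∎

**Proposition 5.4.** *The map $\Delta$ is coassociative, and*
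$$(\iota\otimes\Delta)R=R_{12}R_{13},\qquad(\Delta\otimes\iota)R=R_{13}R_{23}.$$

*Proof.* Both $(\Delta\otimes\iota)\Delta$ and $(\iota\otimes\Delta)\Delta$ are tame, and they agree on $p$ and $u$. On the core $\mathcal E$, both send $x$ to $x\otimes1\otimes1+K\otimes x\otimes1+K\otimes K\otimes x$. So they are equal.

Put $\Omega=R_{13}^\ast R_{12}^\ast(\iota\otimes\Delta)R$. Coassociativity says that $(\hat\pi\otimes\iota\otimes\iota)\Omega$ commutes with $M\otimes1\otimes1$. By (4.2), $\Omega\in1\otimes M\otimes M$. So $\Omega$ is unchanged under conjugation by $e^{i\tau p_1}$, which replaces $s_1$ by $s_1-\hbar\tau/2$. As $\tau\to\infty$, the conjugates of $R$ tend to $\chi$ strongly. Hence
$$\Omega=\chi_{13}^\ast\chi_{12}^\ast(\iota\otimes\Delta)\chi=1.$$
The second identity follows from $R_{21}=R$. ∎

## 6 Haar weights

Put $Q=e^{2s}$ and $\psi(f)={\rm Tr}(QfQ)$. This is a normal, semi-finite, faithful weight on $M$. We prove that it is right invariant by showing that a partial transpose of $W$ is unitary. Bars denote complex conjugation, and we put $v'=s_2-s_1-p_1-p_2$.

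**Lemma 6.1.** *Suppose that $f$ and $Lf$ are bounded functions. Then, for $\xi,\xi',\eta,\eta'\in\mathcal E(L^2(\mathbb R))$,*
$$\langle f(v)\chi_c(\xi\otimes\eta'),Q\xi'\otimes\eta\rangle=\langle(Lf)(v')\chi_c(\bar\xi'\otimes\eta'),Q\bar\xi\otimes\eta\rangle.$$

*Proof.* All the vectors involved lie in $\mathcal E$. So the two sides have the form $\int fg$ and $\int(Lf)g'$, with spectral densities $g,g'\in\mathcal E(L^2(\mathbb R))$ that do not depend on $f$. We must show that the transpose of $L$ maps $g'$ to $g$. It suffices to test this on $f=e^{i\tau v}$, for which $Lf=e^{\hbar\tau-i\hbar\tau^2/4}f$. Since $(\chi_ch)(s_1,s_2)=h(s_1,s_2-s_1)$, both sides then equal
$$e^{\hbar\tau-i\hbar\tau^2/4}\iint e^{i\tau(s_2-s_1)+2s_1}\,\xi(s_1)\,\eta'(s_2-s_1)\,\overline{\xi'(s_1+\hbar\tau/2)\,\eta(s_2)}\;ds_1\,ds_2 .\qquad∎$$

**Proposition 6.2.** *There is a unitary $\widetilde W$ on $H\otimes H$ such that, for $\xi,\xi'\in{\rm Dom}(Q)$ and $\eta,\eta'\in H$,*
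$$\langle W(\xi\otimes\eta'),Q\xi'\otimes\eta\rangle=\langle\widetilde W(\bar\xi'\otimes\eta'),Q\bar\xi\otimes\eta\rangle.$$

*Proof.* Put $\Gamma=G\chi_f$. Let $\widetilde\Gamma$ be obtained by transposing the first leg of this matrix and applying $L$ to its entries. By Lemma 6.1 it suffices to show that $\widetilde\Gamma$ is a function with unitary values. We can then take $\widetilde W=\widetilde\Gamma(v')\chi_c$.

The matrix $\chi_f$ commutes with $a_1$ and $a_1^\ast$, so $\Gamma$ solves (4.3). From $\Gamma u_1=u_1u_2\Gamma$ we get
$$b\,\Gamma=a_2u_2^{-1}\Gamma u_1,\qquad b^\ast\Gamma=a_2^\ast u_2\Gamma u_1^{-1}.$$
Substitute this in (4.3), transpose the first leg and apply $L$. The matrix $a$ is real and $u$ is diagonal, so (2.3) gives
$$(S^{-1}\widetilde\Gamma)a_1^\ast=(a_1^\ast-q^{-1}w\,u_1a_2u_2^{-1})\widetilde\Gamma,\qquad(S^{-1}\widetilde\Gamma)a_1=(a_1-q^{-1}w\,u_1^{-1}a_2^\ast u_2)\widetilde\Gamma.$$
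Now apply $S$ and conjugate all entries. We find that the entrywise conjugate $\Xi$ of $\widetilde\Gamma$ solves (4.3) with
$$b=u\otimes a',\qquad a'=-q^{3/4}a^\ast u^{-1}.$$
Here we used that $a'^\ast=-q^{3/4}au$.

By (O), some unitary matrix conjugates $(a,N)$ into $(a',k-1-N)$. Conjugating the second leg of $G$ by it gives a unitary valued solution $G'$ of the same system, with
$$\Pi_0G'\Pi_0=\Phi\big(v-\tfrac{i\hbar}2(k-1-N_2)\big)\Pi_0.$$
On the other hand, $\Pi_0\Gamma\Pi_0=\Phi(v-i\hbar N_2/2)\chi_f\Pi_0$. For $0\leq n\leq k-1$, Lemma 2.4 gives
$$LS^{-n}\Phi=\gamma\,S^{k-1-n}(1/\Phi)=\gamma\,\overline{S^{-(k-1-n)}\Phi}.$$
The conjugate of the partial transpose of $\chi_f$ is $\chi_f^\ast$. So $\Xi$ and $\bar\gamma\,G'\chi_f^\ast$ are solutions with the same corner. By Lemma 4.2 they are equal. ∎

**Theorem 6.3.** *$(M,\Delta)$ is a locally compact quantum group with right Haar weight $\psi$. The corepresentation $R\in M\otimes B(H)$ is regular, and each of its legs generates $M$.*

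*Proof.* Let $\theta_\xi=\langle\,\cdot\,,\xi\rangle\xi$ with $\xi\in{\rm Dom}(Q)$. Choose an orthonormal basis $(\varepsilon_j)$ of $H$ such that each $\varepsilon_j$ is supported in some interval $[n,n+1]$, $n\in\mathbb Z$. For $\eta\in H$, Proposition 6.2 gives
$${\rm Tr}\big(Q\,(\iota\otimes\omega_{\eta,\eta})(W(\theta_\xi\otimes1)W^\ast)\,Q\big)=\sum_{j,l}|\langle W(\xi\otimes\varepsilon_l),Q\varepsilon_j\otimes\eta\rangle|^2=\|Q\xi\|^2\|\eta\|^2.$$
Every $f\in M^+$ with $\psi(f)<\infty$ is a sum $\sum_n\theta_{\xi_n}$ with $\sum_n\|Q\xi_n\|^2=\psi(f)$. So $\psi$ is right invariant.

By (O), there is an antilinear $\ast$-automorphism $J$ of $M$ with
$$J(s)=s-p,\qquad J(p)=-p,\qquad J(a)=ua^\ast,\qquad J(u)=u.$$
We claim that $\Delta J=(J\otimes J)\Delta^{\rm op}$. This is clear on $p$ and $u$. We have $J(K)=(K^\ast)^{-1}$. Up to phase factors, $J(x)$ extends $(K^\ast)^{-1}y$ and $J(y)$ extends $K^{-1}x$. So Proposition 5.1 gives, on $\mathcal E$,
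$$\Delta J(x)=J(x)\otimes J(K)+1\otimes J(x),\qquad\Delta J(y)=J(y)\otimes J(K^\ast)+1\otimes J(y).$$
Composing $J$ with complex conjugation gives a tame representation. By Lemma 5.3, the closures of the right hand sides are therefore $(J\otimes J)\Delta^{\rm op}(x)$ and its adjoint. Thus $\Delta J(x)$ extends $(J\otimes J)\Delta^{\rm op}(x)$, and the same inclusion holds between their adjoints. This proves the claim, so $\psi J$ is a left Haar weight.

For a corepresentation $V$ we have $W_{12}V_{13}W_{12}^\ast=V_{13}V_{23}$, that is, $V_{13}^\ast W_{12}V_{13}=V_{23}W_{12}$. Hence $V\top W_{21}\sim W_{21}$. Taking $V$ regular shows that $W_{21}=(\iota\otimes\hat\pi)R$ is regular. Since $\hat\pi$ is faithful, $R$ is regular. Its first leg generates $M$, and by symmetry so does its second leg. ∎

**Remark 6.4.** The operator $Z=xy-qyx=e^{2s}q^{-N}$ is normal. Its spectrum consists of $k$ rays, which fill a half-plane as $k\to\infty$. Up to a constant factor, its classical counterpart is the function $\frac12|\xi|^2+it$ on the Heisenberg group $\mathbb C\times\mathbb R\subset SU(2,1)$. The range of that function on the whole Heisenberg group is a half-plane.

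## 7 The double

We describe the regular corepresentation of the double $(M\otimes M,\Delta_R)$ in terms of tame representations. The Drinfeld–Jimbo relations can then be read off on $\mathcal E$.

**Definition 7.1.** A *pair* $\mathsf p=(U,V)$ consists of two corepresentations of $(M,\Delta)$ on the same Hilbert space. It has *type* $(\mu,\nu)\in\{0,1\}^2$ if
$$U_{13}R_{12}^\mu V_{23}=V_{23}R_{12}^\nu U_{13}.$$
We put $X_{\mathsf p}=U_{13}^\ast V_{23}$. The product of two pairs acts on the tensor product of their spaces and is given by $\mathsf p\circ\mathsf p'=(U'_{13}U_{12},\,V_{12}V'_{13})$.

**Lemma 7.2.**

1. *If $\mathsf p$ has type $(\mu,\nu)$ and $\mathsf p'$ has type $(\nu,\lambda)$, then $\mathsf p\circ\mathsf p'$ has type $(\mu,\lambda)$. Moreover, $X_{\mathsf p\circ\mathsf p'}=X_{\mathsf p}\top X_{\mathsf p'}$.*
2. *$X_{\mathsf p}$ is a corepresentation of the double if and only if $\mathsf p$ has type $(1,1)$. It is a corepresentation of the tensor product of $(M,\Delta^{\rm op})$ and $(M,\Delta)$ if and only if $\mathsf p$ has type $(0,0)$.*
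3. *$X_{\mathsf p}$ determines $\mathsf p$.*

*Proof.* (1) We suppress the legs. Since $U'$ commutes with $V$, and $U$ commutes with $V'$,
$$U'UR^\mu VV'=VU'R^\nu V'U=VV'R^\lambda U'U.$$
The second claim follows from the first commutation.

(2) The corepresentation identity for the double reads
$$R_{23}^\ast U_{15}^\ast U_{35}^\ast V_{25}V_{45}R_{23}=U_{15}^\ast V_{25}U_{35}^\ast V_{45}.$$
This is equivalent to $U_{35}R_{23}V_{25}=V_{25}R_{23}U_{35}$. For the tensor product, replace $R$ by $1$.

(3) Suppose that $U_{13}^\ast V_{23}=U'^\ast_{13}V'_{23}$. Then $(U'U^\ast)_{13}=(V'V^\ast)_{23}$, so $V'=(1\otimes d)V$ for a unitary $d$. Since $V$ and $V'$ are both corepresentations, $d=1$. ∎

For normal representations $\sigma_\pm$ of $M$ on the same space, we write $(\sigma_-,\sigma_+)$ for the pair $((\iota\otimes\sigma_-)R,(\iota\otimes\sigma_+)R)$. Proposition 5.4 gives
$$(\sigma_-,\sigma_+)\circ(\sigma_-',\sigma_+')=\big((\sigma_-\otimes\sigma_-')\Delta^{\rm op},\,(\sigma_+\otimes\sigma_+')\Delta\big).\tag{7.1}$$
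The identity $W_{23}R_{12}W_{23}^\ast=R_{12}R_{13}$ says that $\mathsf h=(\iota,\hat\pi)$ has type $(1,0)$. By the symmetry of $R$, the pair $\mathsf h'=(\hat\pi,\iota)$ has type $(0,1)$. The pair $\mathsf c=(\iota\otimes1,1\otimes\iota)$ on $H\otimes H$ has type $(0,0)$. So
$$\mathsf r=\mathsf h\circ\mathsf c\circ\mathsf h'$$
has type $(1,1)$. By Lemma 5.3 it consists of two tame representations on $H^{\otimes4}$.

**Proposition 7.3.** *$X_{\mathsf r}$ is a regular corepresentation of the double.*

*Proof.* By Theorem 2.1 and Lemma 7.2, the multiplicative unitary of the double is $X_{\mathsf w}$ for a pair $\mathsf w$ of type $(1,1)$. By Theorem 6.3, $X_{\mathsf c}$ is regular for the tensor product quantum group. The pair $\mathsf h\circ\mathsf h'$ has type $(1,1)$, and $\mathsf h'\circ\mathsf w\circ\mathsf h$ has type $(0,0)$. Lemma 7.2(3) allows us to use $\sim$ for pairs. Applying Fell's principle first for the double and then for the tensor product gives
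$$\mathsf w\sim\mathsf r\circ\mathsf w\circ(\mathsf h\circ\mathsf h')=\mathsf h\circ\big(\mathsf c\circ(\mathsf h'\circ\mathsf w\circ\mathsf h)\big)\circ\mathsf h'\sim\mathsf h\circ\mathsf c\circ\mathsf h'=\mathsf r.\qquad∎$$

For a pair $(\sigma_-,\sigma_+)$ we write $x_\pm=\sigma_\pm(x)$, and similarly $y_\pm$, $p_\pm$, $u_\pm$ and $K_\pm$.

**Proposition 7.4.** *Each of the pairs $\mathsf h,\mathsf c,\mathsf h',\mathsf r$ satisfies the following relations on $\mathcal E$, where $(\mu,\nu)$ is its type:*
$$[p_-,x_+]=-\mu\tfrac{i\hbar}2x_+,\qquad[p_+,x_-]=-\nu\tfrac{i\hbar}2x_-,\qquad[p_+,p_-]=(\mu-\nu)\tfrac{i\hbar}2,$$
$$u_-x_+=\zeta^{-\mu}x_+u_-,\qquad u_+x_-=\zeta^{-\nu}x_-u_+,\qquad u_+u_-=\zeta^{\mu-\nu}u_-u_+,$$
$$[x_+,x_-]=i(\nu K_+-\mu K_-),\qquad[x_+,y_-]=0.$$

*Proof.* The claim is trivial for $\mathsf c$. For $\mathsf h$ and $\mathsf h'$, the first two lines are immediate from the definition of $\hat\pi$. The third follows from
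$$\hat\pi(x)x=iq^{N+1}[N]K,\qquad x\hat\pi(x)=iq^N[N+1]K,\qquad\hat\pi(x)y=y\hat\pi(x)=i(a^\ast)^2q^NK.$$

It remains to show that the relations pass to the product of a pair of type $(\mu,\nu)$ and a primed pair of type $(\nu,\lambda)$. By (7.1), the $p_\pm$ add, the $u_\pm$ multiply, and
$$x_+''=x_+\otimes1+K_+\otimes x_+',\qquad x_-''=x_-\otimes K_-'+1\otimes x_-'.$$
The first two lines follow by adding exponents. For the third, observe that $K_+\otimes x_+'$ commutes with $x_-\otimes K_-'$ and with $y_-\otimes K_-'^\ast$. Indeed, the two legs contribute the inverse factors $q^{\mp2\nu}$ in the first case and $q^{\pm\nu}$ in the second. Hence $[x_+'',y_-'']=0$ and
$$[x_+'',x_-'']=i(\nu K_+-\mu K_-)\otimes K_-'+iK_+\otimes(\lambda K_+'-\nu K_-')=i(\lambda K_+''-\mu K_-'').\qquad∎$$

## 8 The quantum group $SU_q(2,1)$

The double contains two copies of the Cartan subgroup. We remove the superfluous copy and prove the main theorem. From now on $(\sigma_-,\sigma_+)=(U,V)$ denotes the pair $\mathsf r$, and $X=X_{\mathsf r}$.

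### The central quotient

By Proposition 7.4, the linear form $t=p_++p_-$ and the matrix $z_0=u_+u_-$ commute with $\sigma_\pm(M)$. Let $\mathcal K_0=\ker(z_0-1)$.

Let $\hat u$ act in the second factor of $H^{\otimes4}$. It permutes the $m$ eigenspaces of $z_0$ cyclically and commutes with $\sigma_+(M)$. The same holds for the third factor and $\sigma_-$. So $\mathcal K_0\neq0$, and both $\sigma_\pm$ remain faithful on $\mathcal K_0$.

Define representations $\sigma_\pm^0$ on $\mathcal K_0$ by the substitutions
$$p_\pm\mapsto p_\pm-t/2,\qquad\sigma_-(s)\mapsto\sigma_-(s)-t/2.$$
They are tame by Lemma 5.3. They are faithful, since the images of $z$ are unchanged. By construction, $\sigma_-^0(K)=\sigma_+^0(K)^{-1}$.

The pair $\mathsf r_0=(\sigma_-^0,\sigma_+^0)$ is the restriction to $\mathcal K_0$ of $(e^{ip\otimes t/\hbar}U,\,Ve^{ip\otimes t/\hbar})$. It has type $(1,1)$, because $t$ is central and $R$ commutes with $p_1-p_2$. On $\mathcal K_0$ we have
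$$X_0:=X_{\mathsf r_0}=X\,e^{i(p_2-p_1)t_3/\hbar}.\tag{8.1}$$

Let $g=e^{i\tau p}u^n$ with $\tau\in\mathbb R$ and $n\in\mathbb Z$. The identity $\Delta(g)=g\otimes g$ reads $(g^\ast\otimes1)W(g\otimes1)=(1\otimes g)W$. Since the first leg of $W$ generates $\hat\pi(M)$, there is an automorphism $\kappa_g$ of $M$ with $(\kappa_g\otimes\iota)R=(1\otimes g)R$. For $\vartheta_g=\kappa_{g^\ast}\otimes\kappa_g$ we obtain
$$(\vartheta_g\otimes\iota)X=(1\otimes z_g)X,\qquad z_g=\sigma_-(g)\sigma_+(g)=e^{i\tau t}z_0^n.\tag{8.2}$$
The same computation gives $(\vartheta_g\otimes\iota)X_0=X_0$. So $X_0\in M_0\otimes B(\mathcal K_0)$, where
$$M_0=\{f\in M\otimes M\mid\vartheta_g(f)=f\text{ for all }g\}.$$

**Proposition 8.1.** *$(M_0,\Delta_R)$ is a locally compact quantum group, and $X_0$ is a regular corepresentation of it.*

*Proof.* Since $z_g$ is central, (8.2) gives $\Delta_R\vartheta_g=(\vartheta_g\otimes\iota)\Delta_R=(\iota\otimes\vartheta_g)\Delta_R$. Hence $\Delta_R(M_0)\subseteq M_0\otimes M_0$.

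By Proposition 7.3, $z_g$ corresponds to a central group-like unitary $\hat z_g$ in the dual of the double. By (8.2), $\vartheta_g$ is conjugation by $\hat z_g^\ast$ on the GNS-space. The scaling group and the unitary antipode are implemented by the modular operator $\hat\nabla$ and the modular conjugation $\hat J$ of the dual [13]. As $\hat z_g$ is central, it commutes with $\hat\nabla$ and satisfies $\hat J\hat z_g\hat J=\hat z_g^\ast$. So $M_0$ is preserved, and Theorem 2.1(2) applies.

Let $Y$ be a regular corepresentation of $M_0$. Viewing it as a corepresentation of the double, we get a unitary intertwiner between infinite multiples of $Y\top X$ and $X$. Apply $\vartheta_g$ to the intertwining relation. Since $Y$ is fixed, (8.2) shows that the unitary intertwines $1\otimes z_g$ with $z_g$. So it also intertwines $1\otimes t$ with $t$ and $1\otimes z_0$ with $z_0$. By (8.1), $Y\top X_0\sim X_0$. Fell's principle for $M_0$ gives $Y\top X_0\sim Y$. ∎

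We define $SU_q(2,1)$ to be $(M_0,\Delta_R)$. The name refers to the real Lie algebra, and we do not distinguish isogenous groups. The quantum group $(\mathcal M,\delta)$ in the next proof is the dual of $SU_q(2,1)$ with the opposite comultiplication, so it plays the role of the group von Neumann algebra.

### The main theorem

**Theorem 8.2.** *Let $|q|=1$ and $q\neq\pm1$. The following are equivalent:*

1. *$U_q(\mathfrak{su}(2,1))$ is integrated by a locally compact quantum group $(\mathcal M,\delta)$;*
2. *$U_q(\mathfrak{su}(2,1))$ has a $\ast$-representation on a pre-Hilbert space in which $E_1\neq0$;*
3. *$q=e^{\pm i\pi/k}$ for an integer $k\geq2$.*

*In this case $(\mathcal M,\delta)$ can be chosen quasitriangular: there is a unitary $\mathcal R\in\mathcal M\otimes\mathcal M$ with*
$$\mathcal R\,\delta(\cdot)\,\mathcal R^\ast=\delta^{\rm op},\qquad(\delta\otimes\iota)\mathcal R=\mathcal R_{13}\mathcal R_{23},\qquad(\iota\otimes\delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}.$$

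*Proof.* Passing to conjugate Hilbert spaces exchanges $q$ and $q^{-1}$, so we may assume that $0<\hbar<\pi$. Clearly (1) implies (2). By Proposition 3.1, (2) implies (3).

Assume (3), and let $\mathcal M\subseteq B(\mathcal K_0)$ be generated by $\sigma_-^0(M)$ and $\sigma_+^0(M)$. By Lemma 7.2(3), a unitary on $\mathcal K_0$ commutes with $X_0$ if and only if it commutes with both members of $\mathsf r_0$. With Theorem 6.3, this shows that the last leg of $X_0$ generates $\mathcal M$. By Proposition 8.1, the formula $(\iota\otimes\delta)X_0=X_0\top X_0$ makes $\mathcal M$ a locally compact quantum group. Lemma 7.2 and (7.1) give
$$\delta\sigma_+^0=(\sigma_+^0\otimes\sigma_+^0)\Delta,\qquad\delta\sigma_-^0=(\sigma_-^0\otimes\sigma_-^0)\Delta^{\rm op}.\tag{8.3}$$

On $\mathcal D=\mathcal E(\mathcal K_0)$ put
$$\rho(K_1)=\sigma_+^0(K),\qquad\rho(E_1)=\sigma_+^0(x),\qquad\rho(F_1)=-\frac{\sigma_-^0(x)}{2\sin\hbar},$$
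and let $K_2,E_2,F_2$ act by the adjoints. The Serre relations and the commutation relations with the $K_j$ follow from (4.1) and $\sigma_-^0(K)=\sigma_+^0(K)^{-1}$. Multiplying the last line of Proposition 7.4 by $e^{-t/2}$ gives
$$[\rho(E_1),\rho(F_1)]=\frac{\rho(K_1)-\rho(K_1)^{-1}}{2i\sin\hbar},\qquad[\rho(E_1),\rho(F_2)]=0.$$
The remaining relations are the adjoints of these. So $\rho$ is a $\ast$-representation, and $\rho(E_1)\neq0$.

Since $\sigma_\pm^0$ are tame and $x,K$ generate $M$, condition (1) of Definition 2.2 holds. Condition (2) follows from (8.3), Proposition 5.1 and Lemma 5.3(2).

Finally, put $\mathcal R=(\sigma_+^0\otimes\sigma_-^0)R$. The last two identities of the theorem follow from (8.3) and Proposition 5.4. For the first, write $\mathsf r_0=(U^0,V^0)$, so that $U^0_{13}R_{12}V^0_{23}=V^0_{23}R_{12}U^0_{13}$. Slicing the second leg, respectively the first leg, gives for $f\in M$
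$$U^0\,(\iota\otimes\sigma_+^0)\Delta(f)=(\iota\otimes\sigma_+^0)\Delta^{\rm op}(f)\,U^0,\qquad(\iota\otimes\sigma_-^0)\Delta^{\rm op}(f)\,V^0=V^0\,(\iota\otimes\sigma_-^0)\Delta(f).$$
Apply $\sigma_+^0\otimes\iota$ to the first identity. Apply $\sigma_-^0\otimes\iota$ and then the flip to the second. We obtain $\mathcal R\,\delta(\cdot)=\delta^{\rm op}(\cdot)\,\mathcal R$ on $\sigma_+^0(M)$ and on $\sigma_-^0(M)$, and hence on $\mathcal M$. ∎

By (8.3) and the faithfulness of $\sigma_\pm^0$, the two quantum Borel groups are closed quantum subgroups of $SU_q(2,1)$.

The representation $\rho$ is not faithful, since $\rho(E_j)^k=\rho(F_j)^k=0$. The last proposition shows that such extra relations only occur in degrees that tend to infinity as $q\to1$.

**Proposition 8.3.** *The representation $\rho$ is injective on the span of the words of length less than $k/2$ in $E_j,F_j,K_j^{\pm1}$.*

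*Proof.* By the defining relations, such a word is a linear combination of products
$$f(F_1,F_2)\,K_1^lK_2^{l'}\,g(E_1,E_2),\qquad|l|+|l'|<k/2.$$
Here $f$ and $g$ run through the monomials $y^{n_1}Z^{n_2}x^{n_3}$ of degree less than $k/2$, where $Z=xy-qyx$. We show that the images of these products are linearly independent.

On $H$, the operators $e^{cp}u^ny^{n_1}Z^{n_2}x^{n_3}$ with $c\in\mathbb R$ and $|n|<m/2$ are linearly independent. Indeed, the exponential factor, the power of $z$ and the shift of $N$ determine $c$, $n$, $n_1+n_2$ and $n_2+n_3$. When these are fixed, the monomials form a triangular system, since each kills $e_j$ for $j<n_3$ but does not kill $e_{n_3}$.

Suppose that a non-trivial linear combination of the products vanishes on $\mathcal D$. Each of $\rho(F_1)$ and $\rho(E_1)$ is a sum of three terms. The middle terms are multiples of
$$e^{-t/2}(1\otimes x\otimes1\otimes\hat\pi(K)),\qquad\hat\pi(K)\otimes1\otimes x\otimes1.$$
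Conjugation by $e^{i\tau p}$ in the second and third factors rescales these two terms independently. It fixes the other terms and the $\rho(K_j)$. Taking the lexicographically highest bidegree, we obtain a non-trivial relation involving only the middle terms and the $\rho(K_j)$.

These operators commute with $\hat u$ in the second factor, so the relation holds on all of $\mathcal E(H^{\otimes4})$. Up to a common power of $e^{-t/2}$, its summands are non-zero elementary tensors. Their second and third factors are
$$f(x,y)\,e^{-(l+l')p/2}\otimes e^{(l+l')p/2}u^{l-l'}g(x,y).$$
These are linearly independent by the second paragraph, a contradiction. ∎
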